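\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cD}{\mathcal D}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\SL}{\operatorname{SL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{problem}{Problem}[section]
\numberwithin{equation}{section}

\begin{document}

\centerline{\bf THE LEVI PROBLEM AND THE UNION PROBLEM}
\centerline{\bf ON SINGULAR STEIN SPACES}

\bigskip
\bigskip

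{\noindent \small A{\scriptsize BSTRACT}. \footnotesize The Levi problem asks whether a locally Stein open subset of a Stein space is Stein. The answer is positive for manifolds by Docquier-Grauert and for isolated singularities by Andreotti-Narasimhan. We show that it is negative for normal Stein spaces of every dimension $n\geq 4$, even for the complement of a hypersurface. A criterion of Nakai-Moishezon type shows that four is the least dimension in which such a complement can be a counterexample. We also answer the union problem negatively: in every dimension $n\geq4$, a normal Stein space with a single singular point can contain an increasing sequence of Stein open sets whose union is not Stein.}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

An open subset $\Omega$ of a complex space $X$ is called locally Stein if every point of $X$ has an open neighborhood $W$ such that $\Omega\cap W$ is Stein. All complex spaces in this paper are reduced and second countable. By Oka's theorem, a locally Stein open subset of $\C^n$ is Stein. By the theorem of Behnke-Stein \cite{BS}, so is the union of an increasing sequence of Stein open subsets of $\C^n$. Docquier-Grauert \cite{DG} extended both results to open subsets of Stein manifolds. Their singular versions are two classical problems of several complex variables (cf. \cite{Siu, FN, Co}).

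\begin{problem}[Levi problem]\label{plevi}
Is every locally Stein open subset of a Stein space Stein?
\end{problem}

\begin{problem}[Union problem]\label{punion}
Let $\Omega_1\subset\Omega_2\subset\cdots$ be Stein open subsets of a Stein space. Is $\bigcup_j\Omega_j$ Stein?
\end{problem}

Andreotti-Narasimhan \cite{AN} answered Problem \ref{plevi} positively when the singularities are isolated, and Col\c toiu-Diederich \cite{CD2} extended this to unbranched Riemann domains. Partial results on both problems for arbitrary singularities are due to Forn\ae ss-Narasimhan \cite{FN}. Col\c toiu-Diederich \cite{CD1} disproved the related hypersection conjecture, but their open set does not answer Problem \ref{plevi}. As for Problem \ref{punion}, Forn\ae ss \cite{Fo} found a non-Stein increasing union of Stein manifolds when no ambient Stein space is required, and Col\c toiu-Tib\u ar \cite{CT} proved that increasing unions in two-dimensional Stein spaces satisfy the disk condition. To our knowledge both problems have remained open, the second even for isolated singularities.

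Our two main theorems give negative answers.

\begin{theorem}\label{main1}
For every $n\geq4$ there exist an $n$-dimensional normal Stein space $X$ with $\dim\Sing X=1$ and a hypersurface $A\supset\Sing X$ such that $X\setminus A$ is connected and locally Stein, but not Stein.
\end{theorem}

Here a hypersurface is a closed analytic subset of pure codimension one. By \cite{AN}, the singular locus in Theorem \ref{main1} has the least possible dimension.

\begin{theorem}\label{main2}
For every $n\geq4$ there exist an $n$-dimensional normal Stein space $X$ with exactly one singular point and Stein open subsets $\Omega_1\subset\Omega_2\subset\cdots$ of $X\setminus\Sing X$ whose union is connected and not Stein.
\end{theorem}

The failure already occurs for bounded sets, and it is concentrated along the singularities.

\begin{corollary}\label{cor1}
Let $\Omega\subset X$ be the non-Stein open set of Theorem \ref{main1} or of Theorem \ref{main2}.
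\begin{enumerate}
\item There is a Stein open set $X'\Subset X$ such that $\Omega\cap X'$ is not Stein. Hence both problems have negative answers for relatively compact open sets.
\item There is no open neighborhood $W$ of $\Sing X$ for which $\Omega\cap W$ is Stein.
\end{enumerate}
\end{corollary}

Our next theorem has a parallel in Song's proof \cite{So} of the Nakai-Moishezon criterion for the $J$-equation, which builds on \cite{DP, Ch}. To handle a singular variety, Song passes to a resolution, turns strict positivity of intersection numbers into a potential away from a smaller analytic set, and glues this potential to one given near that set. The proof of Theorem \ref{main3} resembles this scheme, with exhaustion functions in place of subsolutions. The corresponding numerical condition is as follows.

\begin{definition}\label{defpos}
Let $A$ be a hypersurface in a normal complex space $X$. We say that $A$ is positive at $x\in A$ if there exist a neighborhood $X'$ of $x$, a proper modification $\pi:Y\to X'$ with $\pi^{-1}(x)$ projective, and an effective Cartier divisor $G$ on $Y$ with support $\pi^{-1}(A)$, such that
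\begin{equation}\label{nm}
G^{m}\cdot V>0
\end{equation}
for every irreducible subvariety $V\subset\pi^{-1}(x)$ of dimension $m\geq1$.
\end{definition}

Taking $\pi$ to be the identity shows that $A$ is positive wherever $X$ is smooth.

\begin{theorem}\label{main3}
Let $A$ be a hypersurface in a normal Stein space $X$, and let $Z\subset X$ be a closed set such that $A$ is positive at every point of $A\setminus Z$. Then $X\setminus A$ is Stein if and only if $W\setminus A$ is Stein for some open neighborhood $W$ of $Z$.
\end{theorem}

In dimension three we can always take $Z$ discrete. It follows that the bound $n\geq 4$ in Theorem \ref{main1} is sharp.

\begin{corollary}\label{cor2}
Let $A$ be a closed analytic subset of a Stein space $X$ with $\dim X\leq3$. If $X\setminus A$ is locally Stein, then it is Stein.
\end{corollary}

The counterexamples are related to the borderline case in which condition (\ref{nm}) breaks down, namely a boundary divisor that is nef but has a vanishing intersection number. The model is Serre's ruled surface, where an elliptic curve of self-intersection zero has complement $(\C^*)^2$ \cite[Chapter VI]{Ha}. This complement is Stein, but only by virtue of transcendental functions, and such functions need not persist in families. For Theorem \ref{main1} we let Serre's surface vary over a modular curve, and the monodromy destroys them. For Theorem \ref{main2} we twist a family of Serre's surfaces by a rotation, and they survive exactly when the rotation has finite order. In both cases a cone construction moves the example into a Stein space.

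Several ingredients have earlier sources. The patching of exhaustion functions in \S6 is of the kind used in \cite{AN}. Theorem \ref{main3} is an analytic relative of Goodman's work on affine open sets \cite{Go}; complements of analytic sets in Stein spaces were studied in \cite{Sim, BiS}. The use of cones to produce pseudoconvex open sets in singular Stein spaces goes back to Grauert (cf. \cite{Co}). Non-Stein bundles with Stein base and fiber were found by Skoda \cite{Sk}, Demailly \cite{De} and C\oe ur\'e-Loeb \cite{CL}, and Zaffran \cite{Za} studied bundles with monomial monodromy through their Laurent coefficients. What matters for us is that the bundle in \S4 is an open subset of a projective family over the same base. The passage from rational to irrational rotations in \S5 is in the spirit of Anosov-Katok \cite{AK}.

We do not settle Problem \ref{plevi} for general open sets in dimension three, nor Problem \ref{punion} in dimensions two and three.

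The paper is organized as follows. In \S2 we deduce Corollary \ref{cor2} from Theorem \ref{main3}. In \S3 we collect standard facts and describe the cone construction. The two examples are built in \S4 and \S5, and Theorem \ref{main3} is proved in \S6. Theorems \ref{main1} and \ref{main2} are proved in \S7, and Corollary \ref{cor1} in \S8.

\section{Complements of analytic sets for $\dim\leq3$}

In this section we check the numerical condition (\ref{nm}) in low dimensions.

\begin{lemma}\label{ldim3}
Let $A$ be a hypersurface in a connected normal complex space $X$ with $\dim X\leq3$. Then $A$ is positive outside a closed discrete set.
\end{lemma}

\begin{proof}
If $\dim X\leq2$, then $\Sing X$ is discrete and we are done. Let $\dim X=3$. The statement is local on $X$, so by Hironaka's theorem we may choose a projective resolution $\pi:Y\to X$ such that $\pi^{-1}(A)$ is a locally finite union of smooth connected surfaces $F$. We discard the points $x\in A$ for which one of the following holds.
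\begin{enumerate}
\item $\pi^{-1}(x)$ contains one of the surfaces $F$.
\item $\pi^{-1}(x)$ contains a curve lying in two distinct surfaces $F$, $F'$.
\item $\pi^{-1}(x)$ contains a curve lying in some $F$ with $\dim\pi(F)=2$.
\item $\pi^{-1}(x)$ contains a zero of $d(\pi|_F)$ for some $F$ with $\dim\pi(F)=1$.
\end{enumerate}
In each case $x$ is the image of a member of a locally finite family of irreducible analytic subsets of $Y$ on which $\pi$ is constant. Since $\pi$ is proper, the discarded set is closed and discrete.

Let $x\in A$ be one of the remaining points. The fiber $\pi^{-1}(x)$ is connected because $X$ is normal, and it has dimension at most one. If it is a point, (\ref{nm}) is vacuous. Otherwise let $C_1,\dots,C_r$ be its irreducible components. Each $C_i$ lies in exactly one $F$, and this $F$ has one-dimensional image. The map $\pi|_F$ has constant rank one near $F\cap\pi^{-1}(x)$, so this set is a smooth curve and $C_i$ is one of its connected components. After shrinking $X$ around $x$, we can therefore write
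$$\pi^{-1}(A)=F_0\cup F_1\cup\dots\cup F_r,$$
where $F_0$ is the union of the surfaces with two-dimensional image, the $F_j$ are reduced divisors, and $C_i\subset F_j$ if and only if $i=j$. As $A$ has pure dimension two, $\pi(F_0)=A$. In particular $F_0$ meets $\pi^{-1}(x)$.

Put $d_0=0$. For $i\geq1$ let $d_i$ be the least length $d$ of a chain $C_{i_1},\dots,C_{i_d}=C_i$ in which $C_{i_1}$ meets $F_0$ and consecutive curves meet. We have $F_j\cdot C_i\geq0$ for all $j\neq i$, and $F_j\cdot C_i\geq1$ for some $j$ with $d_j=d_i-1$. Hence
$$\Big(\sum_{j=0}^r\epsilon^{d_j}F_j\Big)\cdot C_i\ \geq\ \epsilon^{d_i-1}\big(1+\epsilon\,F_i\cdot C_i\big)>0$$
for all $i$ if $\epsilon>0$ is a small rational number. A multiple of this divisor is the required $G$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}, assuming Theorem \ref{main3}]
A complex space is Stein if and only if its normalization is Stein \cite{N2}. So we may assume that $X$ is normal and connected, and that $\emptyset\neq A\neq X$. By the second Riemann extension theorem, $X\setminus A$ cannot be locally Stein at a general point of a component of $A$ of codimension at least two. Thus $A$ is a hypersurface.

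Let $Z$ be the discrete set given by Lemma \ref{ldim3}. Its points have pairwise disjoint Stein neighborhoods $W_z$ such that each $W_z\setminus A$ is Stein. Theorem \ref{main3} applies with $W=\bigcup_zW_z$.
\end{proof}

\section{Set-up}

Besides Cartan's Theorems A and B and Grauert's direct image and base change theorems, we will use the following standard facts.

\begin{enumerate}
\item[(S1)] A complex space is Stein if and only if it has a smooth strictly plurisubharmonic exhaustion function \cite{N1}.
\item[(S2)] Let $\rho$ be a smooth plurisubharmonic function on a complex space $\Omega$. If $\{\rho<c\}$ is Stein for every $c$, then $\Omega$ is Stein. Indeed, each of these sets is Runge in the larger ones \cite{N1}, and the union of an increasing Runge sequence of Stein spaces is Stein \cite{St}.
\item[(S3)] The complement of the zero section in a holomorphic line bundle over a Stein manifold is Stein \cite{MM}.
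\item[(S4)] A holomorphically convex manifold $Y$ has a Remmert reduction $\pi:Y\to X$. This is a proper surjection onto a normal Stein space with $\pi_*\cO_Y=\cO_X$, and two points have the same image if and only if $\cO(Y)$ does not separate them.
\end{enumerate}

Let $B$ be a connected Stein manifold, possibly a point. Let $p:N\to B$ be a proper holomorphic submersion with connected fibers $N_b$ of positive dimension, and let $L$ be a line bundle on $N$ that is ample on every fiber. We denote by $\varpi:Y\to N$ the total space of $L^{-1}$ and identify $N$ with the zero section.

\begin{lemma}\label{lcone}
The manifold $Y$ is holomorphically convex. Its Remmert reduction $\pi:Y\to X$ contracts each $N_b$ to a point and maps $Y\setminus N$ biholomorphically onto $X\setminus\pi(N)$. The map $p\circ\varpi$ descends to a holomorphic map $\bar p:X\to B$.
\end{lemma}

\begin{proof}
A section of $L^k$ is a holomorphic function on $Y$ that is homogeneous of degree $k$ on the fibers of $\varpi$. Fix $b\in B$. For all large $k$, the bundle $L^k|_{N_b}$ is very ample and has no higher cohomology. By base change and Theorem B, all its sections extend to $N$. These sections, for two consecutive values of $k$, together with $\cO(B)$, separate any two points of $Y$ that do not lie in the same $N_b$.

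Let $K\subset Y$ be compact. Its holomorphic hull lies over a compact set $Q\subset B$. Finitely many sections of positive powers of $L$ have no common zero on $p^{-1}(Q)$. They are bounded on the hull, so the hull is compact. The remaining assertions follow from (S4).
\end{proof}

For an open set $U\subset N$ we define
$$\Omega(U)=\pi\big(\varpi^{-1}(U)\setminus N\big).$$
This is an open subset of the regular part of $X$, and it is a $\C^*$-bundle over $U$.

\begin{lemma}\label{ltransfer}
If $U$ is Stein, then $\Omega(U)$ is Stein. If $\Omega(U)$ is Stein, then $\cO(U)$ separates the points of $U$.
\end{lemma}

\begin{proof}
The first statement is (S3). For the second, let $u_0\neq u_1$ be points of $U$. The fibers over them are disjoint closed submanifolds of $\Omega(U)$. By Theorem B there is $f\in\cO(\Omega(U))$ equal to $0$ on the first fiber and to $1$ on the second. The average of $f$ under the circle action is holomorphic and constant on every fiber. It descends to a function on $U$ that separates $u_0$ from $u_1$.
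\end{proof}

\section{Serre's surface over a modular curve}

The goal of this section is the following proposition.

\begin{proposition}\label{pmod}
There exist $p:N\to B$ and $L$ as in \S3, with $\dim B=1$ and $\dim N=3$, and a hypersurface $D\subset N$ meeting every fiber, such that $U=N\setminus D$ has the following properties.
\begin{enumerate}
\item $p:U\to B$ is a locally trivial holomorphic bundle with fiber $(\C^*)^2$.
\item Every holomorphic function on $U$ is constant on the fibers of $p$.
\end{enumerate}
\end{proposition}

Let $\HH$ be the upper half plane and let $\Gamma\subset\SL_2(\Z)$ be the principal congruence subgroup of level three. It acts freely on $\HH$. The quotient $B=\Gamma\backslash\HH$ is a noncompact Riemann surface, hence Stein. The group $\Z^2\rtimes\Gamma$ acts on $\HH\times\C^2$ by
$$(\tau,z)\mapsto(\gamma\tau,\gamma z+\nu),\qquad \gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in\Gamma,\quad \nu\in\Z^2,$$
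where $z$ is a column vector. We let $U$ be the quotient. Over a small disk in $B$ it is the product of the disk with $\C^2/\Z^2\cong(\C^*)^2$, which gives (1).

In the coordinates $\zeta=z_1-\tau z_2$ and $w=z_2$, the elements $\nu$ and $\gamma$ send $(\tau,\zeta,w)$ to
$$(\tau,\ \zeta+\nu_1-\tau\nu_2,\ w+\nu_2)\quad\text{and}\quad\Big(\gamma\tau,\ \frac{\zeta}{c\tau+d},\ (c\tau+d)w+c\zeta\Big).$$
The action on $(\tau,\zeta)$ is free and properly discontinuous, and its quotient is the family $\mathcal E\to B$ of elliptic curves $\C/(\Z+\tau\Z)$. The action on $w$ is affine, so it extends to $w\in\PP^1$. The quotient $N$ of $\HH\times\C\times\PP^1$ is a $\PP^1$-bundle over $\mathcal E$, and $U$ is the complement of the section $D=\{w=\infty\}$. Let $F\subset N$ be the preimage of the zero section of $\mathcal E$, and put $L=\cO_N(D+F)$.

\begin{lemma}\label{lample}
$L$ is ample on every fiber $N_b$.
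\end{lemma}

\begin{proof}
On the ruled surface $N_b$ the transition maps are translations in $w$, so the section $D_b$ has trivial normal bundle. Thus $D_b^2=F_b^2=0$ and $D_b\cdot F_b=1$. In particular both curves are nef and $(D_b+F_b)^2=2$. An irreducible curve $C$ with $F_b\cdot C=0$ is a fiber of the ruling, and then $D_b\cdot C=1$. The Nakai-Moishezon criterion gives the lemma.
\end{proof}

To prove (2) we need a barrier that vanishes near the cusps, where we have no control on holomorphic functions. Let $\nabla$ and $\Delta$ be the gradient and the Laplacian of the hyperbolic metric on $\HH$. For $y=\im\tau$ and $s\in\R$,
\begin{equation}\label{ys}
|\nabla y^s|=|s|\,y^s,\qquad \Delta y^s=s(s-1)y^s.
\end{equation}

\begin{lemma}\label{lcut}
There is a smooth $\Gamma$-invariant function $\phi\leq1$ on $\HH$ such that $\cD=\{\phi>0\}$ is nonempty, $\{\phi\geq0\}$ has compact image in $B$, and $\Delta\phi\geq-\phi/8$ on $\cD$.
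\end{lemma}

\begin{proof}
Let $H(\tau)=\max_{\gamma\in\SL_2(\Z)}\im\gamma\tau$. Its sublevel sets have compact image in $B$. The horoballs $\{\im\gamma\tau>1\}$ form a locally finite family, any two of them are equal or disjoint, and $H=\im\gamma\tau$ on such a horoball. Choose a smooth convex function $\kappa$ on $\R$ with $\kappa=0$ on $(-\infty,1]$ and $\kappa'=1$ on $[2,\infty)$. For $0<\epsilon\leq1/2$, the function $\phi=1-\epsilon\kappa(H)$ is smooth, and (\ref{ys}) gives
$$\Delta\phi=-\epsilon H^2\kappa''(H).$$
This vanishes unless $1\leq H\leq2$, and in that range $\phi\geq1/2$. It suffices to take $\epsilon$ so small that $4\epsilon\sup\kappa''\leq1/16$.
\end{proof}

For $m\in\Z^2\setminus\{0\}$ we put
$$g_m(\tau)=\frac{|m_1\tau+m_2|}{\sqrt{\im\tau}}=(\im\sigma\tau)^{-1/2},$$
where $\sigma\in\SL_2(\R)$ is any matrix with bottom row $(m_1,m_2)$.

\begin{lemma}\label{lbar}
The function $\phi^2g_m$ is subharmonic on $\cD$.
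\end{lemma}

\begin{proof}
Since $\sigma$ is an isometry, (\ref{ys}) gives $|\nabla g_m|=\frac12g_m$ and $\Delta g_m=\frac34g_m$. Therefore, on $\cD$,
\begin{align*}
g_m^{-1}\Delta(\phi^2g_m)&\geq\tfrac34\phi^2-2\phi|\nabla\phi|+2|\nabla\phi|^2+2\phi\Delta\phi\\
&=2\big(|\nabla\phi|-\tfrac12\phi\big)^2+2\phi\big(\Delta\phi+\tfrac18\phi\big)\geq0.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition \ref{pmod}]
Only (2) remains. We lift $f\in\cO(U)$ to $\HH\times\C^2$ and expand it as
$$f(\tau,z)=\sum_{m\in\Z^2}f_m(\tau)e^{2\pi i\,m\cdot z},\qquad f_m\in\cO(\HH).$$
We fix $m\neq0$ and show that $f_m=0$. For every $x\in\R^2$,
\begin{equation}\label{fourier}
f_m(\tau)\,e^{-2\pi m\cdot x}=\int_{[0,1]^2}f(\tau,s+ix)\,e^{-2\pi i\,m\cdot s}\,ds.
\end{equation}
Consider the Euclidean norm $|x|_\tau=|x_1-\tau x_2|/\sqrt{\im\tau}$ on $\R^2$. It satisfies $|\gamma x|_{\gamma\tau}=|x|_\tau$. If $\tau=t+iy$, then $(x_1-tx_2)/\sqrt y$ and $\sqrt y\,x_2$ are orthonormal coordinates for this norm. In these coordinates the linear form $m\cdot x$ has coefficients $m_1\sqrt y$ and $(m_1t+m_2)/\sqrt y$, so its norm is $g_m(\tau)$.

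For $R\geq0$ the invariant set $\{\phi(\tau)\geq0,\ |\im z|_\tau\leq R\}$ has compact image in $U$. Hence $|f|\leq e^{C_R}$ on it for some constant $C_R$. In (\ref{fourier}) we choose $x$ with $|x|_\tau=R$ and $m\cdot x=-Rg_m(\tau)$. This yields
\begin{equation}\label{decay}
\log|f_m|\leq C_R-2\pi R\,g_m\qquad\text{on }\{\phi\geq0\}.
\end{equation}

For $R,\delta>0$, the function
$$v=\log|f_m|+2\pi R\,\phi^2g_m-\delta\log|\sigma\tau+i|$$
is subharmonic on $\cD$ by Lemma \ref{lbar}, unless $f_m$ vanishes identically. Note that $|\sigma\tau+i|>1$. We examine $v$ along the boundary of $\cD$ in $\PP^1$. At a boundary point in $\HH$ we have $\phi=0$, so $\limsup v\leq C_0$ by the case $R=0$ of (\ref{decay}). Next, (\ref{decay}) with $R+1$ in place of $R$ gives
$$v\leq C_{R+1}-2\pi(\im\sigma\tau)^{-1/2}-\delta\log|\sigma\tau+i|\qquad\text{on }\cD.$$
Hence $v\to-\infty$ at every boundary point in $\R\cup\{\infty\}$. By the maximum principle, $v\leq C_0$ on $\cD$. Letting $\delta\to0$, we obtain
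$$\log|f_m|\leq C_0-2\pi R\,\phi^2g_m\qquad\text{on }\cD.$$
The constant $C_0$ does not depend on $R$. Letting $R\to\infty$ shows that $f_m$ vanishes on $\cD$, and hence on $\HH$. Thus $f=f_0(\tau)$.
\end{proof}

\section{Serre's surface twisted by a rotation}

We now construct the example behind Theorem \ref{main2}.

\begin{proposition}\label{prot}
There exist a smooth projective threefold $N$ and Stein open subsets $U_1\subset U_2\subset\cdots$ of $N$ such that $U=\bigcup_jU_j$ is connected and $\cO(U)$ does not separate the points of $U$.
\end{proposition}

Fix $0<q<1$. Let $\DD^*=\{0<|z|<1\}$ and $h(z)=z/(1-z)$. For $\alpha\in\R$ we put $\lambda=e^{2\pi i\alpha}$ and define
$$T(\eta,z,w)=(q\eta,\ \lambda z,\ w+h(z)),\qquad U^\alpha=(\C^*\times\DD^*\times\C)/\langle T\rangle.$$
The action is free and properly discontinuous, as one sees from the first coordinate. For $k\geq1$ we have $T^k(\eta,z,w)=(q^k\eta,\lambda^kz,w+S_k(z))$, where
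\begin{equation}\label{birk}
S_k(z)=\sum_{l=0}^{k-1}h(\lambda^lz)=\sum_{j\geq1}\big(1+\lambda^j+\dots+\lambda^{(k-1)j}\big)z^j.
\end{equation}

\begin{lemma}\label{lproj}
For every $\alpha$, the manifold $U^\alpha$ is biholomorphic to an open subset of a smooth projective threefold.
\end{lemma}

\begin{proof}
Let $g(\eta,z)=(q\eta,\lambda z)$ and $M=(\C^*\times\PP^1)/\langle g\rangle$. This is a $\PP^1$-bundle over the elliptic curve $E=\C^*/q^{\Z}$. Let $o\in M$ be the image of $(1,1)$. We cover $M\setminus\{o\}$ by two open sets. The first, $M_1$, is the complement of the fiber through $o$. The second is $M_2=\{|\eta-1|<\epsilon\}\times(\PP^1\setminus\{1\})$ for a small $\epsilon>0$. We glue $M_1\times\PP^1$ to $M_2\times\PP^1$ by the following relation between their fiber coordinates:
$$w_1=w_2+\frac{h(z)}{\eta-1}.$$

The resulting $\PP^1$-bundle extends across $o$, as in Serre's construction of rank two bundles. Indeed, $x=\eta-1$ and $y=1/h(z)$ are local coordinates at $o$, and $w_1=w_2+1/(xy)$. Hence
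$$\big[\,x^{-1}-yw_1:xw_1\,\big]=\big[-yw_2:y^{-1}+xw_2\,\big].$$
The left side is a M\"obius transformation of $w_1$ with determinant $-1$, holomorphic on $\{x\neq0\}$. The right side is one of $w_2$ with determinant $-1$, holomorphic on $\{y\neq0\}$. Together they trivialize the bundle over a punctured neighborhood of $o$. We thus obtain a holomorphic $\PP^1$-bundle $N\to M$. A $\PP^1$-bundle over a projective manifold is projective \cite{Ko}, so $M$ and $N$ are projective.

Let $U'\subset N$ be the open set given by $0<|z|<1$ and $w_i\neq\infty$. It is an affine line bundle over $(\C^*\times\DD^*)/\langle g\rangle$. We trivialize its pullback to $\C^*\times\DD^*$ with the help of the series
$$s(\eta,z)=\sum_{k<0}\frac{h(\lambda^kz)}{q^k\eta-1}+\sum_{k\geq0}h(\lambda^kz)\Big(\frac1{q^k\eta-1}+1\Big).$$
Since $|h(\lambda^kz)|\leq|z|/(1-|z|)$, both tails converge geometrically on compact sets. So $s$ is meromorphic, with poles only along $\eta\in q^{\Z}$, and $s-h(z)/(\eta-1)$ is holomorphic near $\eta=1$. Shifting the index gives $s\circ g=s-h(z)$.

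The pullback of $w_1$ is invariant under the deck transformation. Hence this transformation sends $w=w_1-s$ to $w+h(z)$. The function $w$ is an affine fiber coordinate where $\eta\notin q^{\Z}$. Near $\eta=1$ it differs from $w_2$ by a holomorphic function of $(\eta,z)$, so it is a fiber coordinate there too. By equivariance the same holds near every $\eta=q^k$. Therefore $U'\cong U^\alpha$.
\end{proof}

\begin{lemma}\label{lrat}
If $\alpha$ is rational, then $U^\alpha$ is Stein.
\end{lemma}

\begin{proof}
Let $k$ be the order of $\lambda$. By (\ref{birk}), $S_k(z)=kz^k/(1-z^k)$, which has no zero on $\DD^*$. In the coordinate $u=w/S_k(z)$, the map $T^k$ becomes $(\eta,z,u)\mapsto(q^k\eta,z,u+1)$. So
$$(\eta,z,u)\mapsto\big(\eta\,q^{-ku},\ z,\ e^{2\pi iu}\big)$$
identifies the quotient by $T^k$ with the Stein manifold $\C^*\times\DD^*\times\C^*$. The manifold $U^\alpha$ is the quotient of the latter by a free action of $\Z/k\Z$. Averaging a strictly plurisubharmonic exhaustion function over this group and applying (S1) completes the proof.
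\end{proof}

\begin{lemma}\label{lirr}
If $\alpha$ is irrational, then every holomorphic function on $U^\alpha$ is independent of $\eta$. In particular, $\cO(U^\alpha)$ does not separate points.
\end{lemma}

\begin{proof}
We first prove an inequality of Denjoy-Koksma type. The numbers $|\lambda^j-1|$, $j\geq1$, are positive and have infimum zero. So there is an infinite set $\mathcal K$ of positive integers $k$ such that $|\lambda^k-1|\leq|\lambda^j-1|$ for $1\leq j\leq k$. Let $k\in\mathcal K$. For $j\leq k$, the coefficient of $z^j$ in (\ref{birk}) has modulus
$$\frac{|\lambda^{jk}-1|}{|\lambda^j-1|}\leq\frac{j\,|\lambda^k-1|}{|\lambda^j-1|}\leq j.$$
For $j>k$ its modulus is at most $k<j$. Therefore
\begin{equation}\label{dk}
|S_k(z)|\leq\frac{|z|}{(1-|z|)^2}\qquad\text{for all }k\in\mathcal K.
\end{equation}

We lift $f\in\cO(U^\alpha)$ and write its Laurent series as $\sum_{l\in\Z}f_l(z,w)\eta^l$. Invariance under $T^k$ and $T^{-k}$ gives
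\begin{align*}
f_l(z,w)&=q^{kl}f_l\big(\lambda^kz,\ w+S_k(z)\big),\\
f_l(z,w)&=q^{-kl}f_l\big(\lambda^{-k}z,\ w-S_k(\lambda^{-k}z)\big).
\end{align*}
Fix $(z,w)$ and let $k\to\infty$ in $\mathcal K$. By (\ref{dk}), the arguments on the right stay in a compact subset of $\DD^*\times\C$. The first identity then shows that $f_l=0$ for $l>0$, and the second that $f_l=0$ for $l<0$. In particular, $f$ takes the same value at the images of $(1,z,w)$ and $(-1,z,w)$, which are distinct points of $U^\alpha$.
\end{proof}

\begin{lemma}\label{lbaire}
For all $\alpha$ in a dense $G_\delta$ subset of $\R$, the manifold $U^\alpha$ is the union of an increasing sequence of relatively compact Stein open subsets.
\end{lemma}

\begin{proof}
We first realize all the $U^\alpha$ on one smooth manifold. Put $t=\log|\eta|/\log q$, so that $t\circ T=t+1$. Choose a smooth function $\vartheta$ on $\R$ that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$, and set
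$$\beta_\alpha(\eta,z)=\sum_{k<0}\vartheta(t+k)\,h(\lambda^kz)+\sum_{k\geq0}\big(\vartheta(t+k)-1\big)h(\lambda^kz).$$
The sums are locally finite, so $\beta_\alpha$ is smooth in $(\alpha,\eta,z)$. Moreover $\beta_\alpha(q\eta,\lambda z)=\beta_\alpha(\eta,z)+h(z)$. Hence the diffeomorphism
$$(\eta,z,w)\mapsto\big(\eta,\ e^{-2\pi i\alpha t}z,\ w-\beta_\alpha(\eta,z)\big)$$
conjugates $T$ to the map $(\eta,z,w)\mapsto(q\eta,z,w)$. It identifies $U^\alpha$ with the fixed manifold $P=E\times\DD^*\times\C$, equipped with a complex structure $J_\alpha$ that depends smoothly on $\alpha$.

Let $K_1\subset K_2\subset\cdots$ be compact sets whose interiors cover $P$. Let $I_j$ be the set of $\alpha$ for which $K_j$ lies in a relatively compact Stein open subset of $(P,J_\alpha)$. We claim that every rational number $\alpha_0$ is an interior point of $I_j$. By Lemma \ref{lrat}, $(P,J_{\alpha_0})$ has a smooth strictly plurisubharmonic exhaustion function $\rho$. Take $c>\max_{K_j}\rho$. The Levi form of $\rho$ with respect to $J_\alpha$ depends continuously on $\alpha$. So for $\alpha$ near $\alpha_0$ it is positive definite on the compact set $\{\rho\leq c\}$. For these $\alpha$, the function $1/(c-\rho)$ is a strictly plurisubharmonic exhaustion of $\{\rho<c\}$, and the claim follows from (S1).

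By Baire's theorem, the intersection of the interiors of the $I_j$ is a dense $G_\delta$ set. For $\alpha$ in this set, every compact subset of $U^\alpha$ has a relatively compact Stein neighborhood. We choose inductively such a neighborhood $U_j$ of $K_j\cup\overline{U_{j-1}}$, starting from $U_0=\emptyset$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prot}]
A dense $G_\delta$ subset of $\R$ is uncountable, so Lemma \ref{lbaire} applies to some irrational $\alpha$. By Lemmas \ref{lproj} and \ref{lirr}, $U=U^\alpha$ has all the required properties.
\end{proof}

\section{Gluing exhaustion functions}

In this section we prove Theorem \ref{main3}. The first lemma turns the numerical condition into potentials away from $Z$. The second glues them to the potential given near $Z$.

\begin{lemma}\label{lpot}
Let $A$ be a hypersurface in a normal Stein space $X$, and suppose that $A$ is positive at $x$. Then there exist $f_1,\dots,f_r\in\cO(X\setminus A)$ such that $\sum_i|f_i|^2$ tends to $+\infty$ at every point of $A$ sufficiently close to $x$.
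\end{lemma}

\begin{proof}
Let $\pi:Y\to X'$ and $G$ be as in Definition \ref{defpos}. By the Nakai-Moishezon criterion, $\cO_Y(G)$ is ample on $\pi^{-1}(x)$. A line bundle that is ample on a fiber of a proper map is relatively ample near that fiber \cite[\S1]{Nk}. After shrinking $X'$, we therefore find $l\geq1$ and finitely many sections $s_j$ of $\cO_Y(lG)$ without common zeros. Let $s_G$ be the canonical section of $\cO_Y(G)$. Since $X$ is normal, the quotients $u_j=s_j/s_G^l$ descend to holomorphic functions on $X'\setminus A$. Since $G$ has support $\pi^{-1}(A)$ and $\pi$ is proper, $\sum_j|u_j|^2$ tends to $+\infty$ along $A\cap X'$.

Let $\cI$ be the ideal sheaf of $A$. The coherent sheaf $\mathcal F_k=\mathcal Hom(\cI^k,\cO_X)$ consists of the holomorphic functions $u$ off $A$ with $\cI^ku\subset\cO_X$. By the Nullstellensatz, $\cI^k\cO_Y\subset\cO_Y(-lG)$ near $\pi^{-1}(x)$ for large $k$. For such $k$, the $u_j$ define germs of $\mathcal F_k$ at $x$. By Theorem A, they are $\cO_{X,x}$-linear combinations of global sections $f_1,\dots,f_r$ of $\mathcal F_k$. Thus $\sum_j|u_j|^2\leq C\sum_i|f_i|^2$ near $x$.
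\end{proof}

\begin{lemma}\label{lglue}
Let $\Omega$ be an open subset of a Stein space $X$. Let $Z\subset X$ be a closed set with an open neighborhood $W$ such that $\Omega\cap W$ is Stein. Suppose that for every $x\in\partial\Omega\setminus Z$ there are finitely many $f_i\in\cO(\Omega)$ such that $\sum_i|f_i|^2$ tends to $+\infty$ at all points of $\partial\Omega$ near $x$. Then $\Omega$ is Stein.
\end{lemma}

\begin{proof}
Let $\rho\geq0$ and $\varphi\geq0$ be smooth strictly plurisubharmonic exhaustion functions of $X$ and of $\Omega\cap W$, respectively. By (S2), it is enough to show that $\Omega_c=\Omega\cap\{\rho<c\}$ is Stein for every $c$.

Choose a smooth function $\theta:X\to[0,1]$ that equals $1$ near $Z$ and has support in $W$. Then $\theta\varphi$, extended by zero, is smooth on $\Omega$. The set $Q=\supp(1-\theta)\cap\{\rho\leq c\}$ is compact and disjoint from $Z$. So there are finitely many $f_i\in\cO(\Omega)$ such that the strictly plurisubharmonic function
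$$\psi=\rho+\sum_i|f_i|^2$$
tends to $+\infty$ at every point of $Q\cap\partial\Omega$. The sets $Q_k=Q\cap\Omega\cap\{\psi\leq k\}$ are then compact. For each integer $k\geq1$, choose $C_k\geq1$ such that $\theta\varphi+C_k\psi$ is strictly plurisubharmonic near $Q_k$. Let $\chi\geq0$ be a smooth convex increasing function with $\chi'(k-1)>C_k$ for all $k\geq 1$, and put
$$\Psi=\theta\varphi+\chi(\psi)+\frac1{c-\rho}\qquad\text{on }\Omega_c.$$

Near a point of $Q\cap\Omega_c$ at which $k-1\leq\psi\leq k$, the function $\chi(\psi)-C_k\psi$ is plurisubharmonic, so $\Psi$ is strictly plurisubharmonic. Near a point of $\Omega_c\setminus Q$ we have $\theta=1$, and the same conclusion holds.

Finally, let $x$ be a boundary point of $\Omega_c\Subset X$. If $\rho(x)=c$, the last term of $\Psi$ tends to $+\infty$ at $x$. Otherwise $x\in\partial\Omega$. Then $\chi(\psi)\to+\infty$ if $x\in Q$, and $\theta\varphi=\varphi\to+\infty$ if $x\notin Q$. All three terms are nonnegative, so $\Psi$ is an exhaustion function. By (S1), $\Omega_c$ is Stein.
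\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
If $X\setminus A$ is Stein, we take $W=X$. The converse follows from Lemmas \ref{lpot} and \ref{lglue} with $\Omega=X\setminus A$.
\end{proof}

\section{Proof of Theorems \ref{main1} and \ref{main2}}

In both proofs we begin with the threefold $N$ constructed above. If $n>4$, we replace $N$ by $N\times\PP^{n-4}$ and $L$ by $L\boxtimes\cO(1)$, and we multiply the open sets $U$ and $U_j$ by $\C^{n-4}$. The space $X$ given by Lemma \ref{lcone} is then a normal Stein space of dimension $n$.

\begin{proof}[Proof of Theorem \ref{main1}]
Take $p:N\to B$, $L$ and $U$ from Proposition \ref{pmod}, and let $\Omega=\Omega(U)\subset X$. This set is connected. The hypersurface $N\setminus U$ meets every $N_b$, and $\pi$ contracts each $N_b$ to a point. Hence
$$A=X\setminus\Omega=\pi\big(\varpi^{-1}(N\setminus U)\big).$$
By the proper mapping theorem $A$ is analytic. It is a hypersurface, because no component of $\varpi^{-1}(N\setminus U)$ lies in the zero section. It contains the curve $\pi(N)$, which in turn contains $\Sing X$.

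Let $x\in X$ and let $B'\subset B$ be a small disk around $\bar p(x)$. By Proposition \ref{pmod} (1),
$$U\cap p^{-1}(B')\cong B'\times(\C^*)^2\times\C^{n-4}$$
is Stein. By Lemma \ref{ltransfer}, $\Omega\cap\bar p^{-1}(B')=\Omega(U\cap p^{-1}(B'))$ is Stein as well. Thus $\Omega$ is locally Stein.

By Proposition \ref{pmod} (2), $\cO(U)$ does not separate points. So $\Omega$ is not Stein, again by Lemma \ref{ltransfer}. Finally, $\Sing X$ cannot be discrete, by \cite{AN}, and therefore it has dimension one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Take $N$, $U_j$ and $U$ from Proposition \ref{prot}. Let $B$ be a point and let $L$ be any ample line bundle on $N$. Then $X$ is smooth away from the point $\pi(N)$. By Lemma \ref{ltransfer}, the sets $\Omega_j=\Omega(U_j)$ form an increasing sequence of Stein open subsets of $X\setminus\pi(N)$. Their union is the connected set $\Omega(U)$. It is not Stein by the same lemma, since $\cO(U)$ does not separate points. The point $\pi(N)$ must be singular, because Problem \ref{punion} has a positive answer on Stein manifolds \cite{DG}.
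\end{proof}

\section{Applications}

We finish by localizing the two examples.

\begin{proof}[Proof of Corollary \ref{cor1}]
(1) Let $\rho$ be a smooth strictly plurisubharmonic exhaustion function of $X$. Since $\Omega$ is not Stein, (S2) provides $c$ such that $\Omega\cap X'$ is not Stein, where $X'=\{\rho<c\}$. The set $X'$ is Stein and relatively compact, and the intersection of two Stein open sets is Stein. So $\Omega\cap X'$ is locally Stein in $X$ in the case of Theorem \ref{main1}. In the case of Theorem \ref{main2}, it is the increasing union of the Stein open sets $\Omega_j\cap X'$.

(2) Suppose that $\Omega\cap W$ is Stein for some open neighborhood $W$ of $\Sing X$. In the case of Theorem \ref{main1}, we apply Theorem \ref{main3} with $Z=\Sing X$ and conclude that $\Omega$ is Stein, a contradiction. In the case of Theorem \ref{main2}, $\Omega$ is locally Stein at every smooth point of $X$ by \cite{BS}, and at the singular point by assumption. The singularity is isolated, so $\Omega$ is Stein by \cite{AN}. This is again a contradiction.
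\end{proof}

\begin{thebibliography}{CD2}

\bibitem[AN]{AN} A. Andreotti and R. Narasimhan, \emph{Oka's Heftungslemma and the Levi problem for complex spaces}, Trans. Amer. Math. Soc. 111 (1964).

\bibitem[AK]{AK} D. V. Anosov and A. B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970).

\bibitem[BS]{BS} H. Behnke and K. Stein, \emph{Konvergente Folgen von Regularit\"atsbereichen und die Meromorphiekonvexit\"at}, Math. Ann. 116 (1939).

\bibitem[BiS]{BiS} J. Bingener and U. Storch, \emph{Restr\"aume zu analytischen Mengen in Steinschen R\"aumen}, Math. Ann. 210 (1974).

\bibitem[Ch]{Ch} G. Chen, \emph{The J-equation and the supercritical deformed Hermitian-Yang-Mills equation}, Invent. Math. 225 (2021).

\bibitem[CL]{CL} G. C\oe ur\'e and J.-J. Loeb, \emph{A counterexample to the Serre problem with a bounded domain of $\C^2$ as fiber}, Ann. of Math. 122 (1985).

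\bibitem[Co]{Co} M. Col\c toiu, \emph{The Levi problem on Stein spaces with singularities. A survey}, Rend. Mat. Appl. 29 (2009).

\bibitem[CD1]{CD1} M. Col\c toiu and K. Diederich, \emph{Open sets with Stein hypersurface sections in Stein spaces}, Ann. of Math. 145 (1997).

\bibitem[CD2]{CD2} M. Col\c toiu and K. Diederich, \emph{The Levi problem for Riemann domains over Stein spaces with isolated singularities}, Math. Ann. 338 (2007).

\bibitem[CT]{CT} M. Col\c toiu and M. Tib\u ar, \emph{On the disk theorem}, Math. Ann. 345 (2009).

\bibitem[De]{De} J.-P. Demailly, \emph{Un exemple de fibr\'e holomorphe non de Stein \`a fibre $\C^2$ ayant pour base le disque ou le plan}, Invent. Math. 48 (1978).

\bibitem[DP]{DP} J.-P. Demailly and M. P\u aun, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. 159 (2004).

\bibitem[DG]{DG} F. Docquier and H. Grauert, \emph{Levisches Problem und Rungescher Satz f\"ur Teilgebiete Steinscher Mannigfaltigkeiten}, Math. Ann. 140 (1960).

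\bibitem[Fo]{Fo} J. E. Forn\ae ss, \emph{An increasing sequence of Stein manifolds whose limit is not Stein}, Math. Ann. 223 (1976).

\bibitem[FN]{FN} J. E. Forn\ae ss and R. Narasimhan, \emph{The Levi problem on complex spaces with singularities}, Math. Ann. 248 (1980).

\bibitem[Go]{Go} J. E. Goodman, \emph{Affine open subsets of algebraic varieties and ample divisors}, Ann. of Math. 89 (1969).

\bibitem[Ha]{Ha} R. Hartshorne, \emph{Ample subvarieties of algebraic varieties}, Lecture Notes in Math. 156, Springer, 1970.

\bibitem[Ko]{Ko} K. Kodaira, \emph{On K\"ahler varieties of restricted type}, Ann. of Math. 60 (1954).

\bibitem[MM]{MM} Y. Matsushima and A. Morimoto, \emph{Sur certains espaces fibr\'es holomorphes sur une vari\'et\'e de Stein}, Bull. Soc. Math. France 88 (1960).

\bibitem[Nk]{Nk} N. Nakayama, \emph{The lower semi-continuity of the plurigenera of complex varieties}, Algebraic Geometry, Sendai 1985, Adv. Stud. Pure Math. 10 (1987).

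\bibitem[N1]{N1} R. Narasimhan, \emph{The Levi problem for complex spaces II}, Math. Ann. 146 (1962).

\bibitem[N2]{N2} R. Narasimhan, \emph{A note on Stein spaces and their normalisations}, Ann. Scuola Norm. Sup. Pisa 16 (1962).

\bibitem[Sim]{Sim} R. R. Simha, \emph{On the complement of a curve on a Stein space of dimension two}, Math. Z. 82 (1963).

\bibitem[Siu]{Siu} Y.-T. Siu, \emph{Pseudoconvexity and the problem of Levi}, Bull. Amer. Math. Soc. 84 (1978).

\bibitem[Sk]{Sk} H. Skoda, \emph{Fibr\'es holomorphes \`a base et \`a fibre de Stein}, Invent. Math. 43 (1977).

\bibitem[So]{So} J. Song, \emph{Nakai-Moishezon criterions for complex Hessian equations}, arXiv preprint, December 2020.

\bibitem[St]{St} K. Stein, \emph{\"Uberlagerungen holomorph-vollst\"andiger komplexer R\"aume}, Arch. Math. 7 (1956).

\bibitem[Za]{Za} D. Zaffran, \emph{Holomorphic functions on bundles over annuli}, Math. Ann. 341 (2008).

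\end{thebibliography}

\end{document}
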